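\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\varepsilon}

\title[Stretch and multiplicities]{Stretch and length multiplicities of semi-arithmetic Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

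\begin{document}

\begin{abstract}
Arithmetic surfaces, and some semi-arithmetic ones, have exponentially large multiplicities in their length spectra. We show that if a single Galois conjugate stretches typical closed geodesics by a large factor, then the surface has at least $e^{(1-\eps)T}$ distinct lengths up to $T$. The required factor depends only on $\eps$. We also show that every Fuchsian group of small critical exponent $h$ has at least $e^{(1-\eps)hT}$ distinct lengths, and that continued fractions with digits in an alphabet of small dimension $h$ have at least $X^{2h(1-\eps)}$ denominators up to $X$. These exponents are optimal up to the factor $1-\eps$. The proof combines a slicing estimate for products of Cantor sets with a density increment.
\end{abstract}

\maketitle

\section{Introduction}

A cofinite Fuchsian group $\Gamma$ is \emph{semi-arithmetic} \cite{SW} if the traces of $\Gamma^{(2)}=\langle\gamma^2\mid\gamma\in\Gamma\rangle$ are integers of a totally real number field. Each embedding $\sigma$ of this field at which the traces are unbounded gives an action $\gamma\mapsto\gamma^\sigma$ of $\Gamma^{(2)}$ on the hyperbolic plane. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT1} compared these actions by means of a Lipschitz constant, the \emph{stretch} $\delta(\Gamma)$. They proved that bounds on the stretch, the coarea and the number of unbounded embeddings leave only finitely many groups, and they constructed groups of arbitrarily large stretch. This paper is about the effect of large stretch on the geometry of the surface.

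Let $\cL_\Gamma(T)$ be the number of distinct translation lengths $\ell(\gamma)\le T$ of hyperbolic elements of $\Gamma$. A surface of finite area has about $e^T/T$ closed geodesics of length at most $T$. For arithmetic groups $\cL_\Gamma(T)=O(e^{T/2})$, so the mean multiplicity of a length grows exponentially \cite{LS}. Bogomolny and Schmit \cite{BS} found numerically that exponential growth persists for some non-arithmetic groups, and they explained it by the slow growth of the conjugate traces. This was proved in \cite{BCDT2} for groups of arithmetic dimension two with a modular embedding; see also \cite{Zue}.

The converse asks for lower bounds on $\cL_\Gamma$, about which less is known. Schmutz's conjecture \cite{Sch} only asserts that $\cL_\Gamma(T)$ is not $O(e^{T/2})$ for non-arithmetic $\Gamma$. Hao \cite{Hao} proved it for non-uniform lattices, and Bogachev \cite{Bog} recently settled the related trace gap conjecture. Hao also obtained the exponent $1-\eps$ on a set of positive measure in moduli space, but this says nothing about groups with algebraic traces, which form a null set.

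We work with the \emph{mean stretch} $\bar\delta(\Gamma)\le\delta(\Gamma)$. It is the largest ratio $\ell(\gamma^\sigma)/\ell(\gamma)$ reached by a set of closed geodesics of full exponential growth (Definition~\ref{def:mean}). Our main result is the following.

\begin{thm}\label{thm1}
For every $\eps>0$ there is $s_0$ such that every semi-arithmetic Fuchsian group with $\bar\delta(\Gamma)>s_0$ satisfies
\[\cL_\Gamma(T)\ge e^{(1-\eps)T}\]
for all sufficiently large $T$.
\end{thm}

The threshold $s_0$ does not depend on the coarea, the arithmetic dimension or the trace field. Seen through a strongly stretching conjugate, most of $\Gamma$ looks like a group with a limit set of small dimension. Theorem~\ref{thm1} is therefore closely related to the next statement, which has no arithmetic hypothesis at all.

\begin{thm}\label{thm2}
For every $\eps>0$ there is $h_0>0$ such that every non-elementary Fuchsian group with critical exponent $h\le h_0$ satisfies
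\[\cL_\Gamma(T)\ge e^{(1-\eps)hT}\]
for all sufficiently large $T$.
\end{thm}

For finitely generated groups the number of all closed geodesics is $O(e^{hT})$, so the exponent is optimal up to the factor $1-\eps$. In particular, a thin subgroup of $\SL(2,\Z)$ with small $h$ has at least $X^{2h(1-\eps)}$ distinct traces up to $X$. Trace sets of thin groups with a cusp, for which $h>1/2$, are studied in \cite{KZ}.

The proof also applies to Zaremba's problem. For a finite set $A$ of at least two positive integers, let $h_A$ be the Hausdorff dimension of the set of real numbers with all partial quotients in $A$. There are $\asymp X^{2h_A}$ fractions $[0;a_1,\dots,a_n]$ with $a_i\in A$ and denominator at most $X$ \cite{Hen}. The elementary lower bound for the number of distinct denominators is $X^{h_A}$, and the improvements of Bourgain and Kontorovich \cite{BK} require $h_A>1/2$.

\begin{cor}\label{cor3}
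For every $\eps>0$ there is $h_0>0$ such that, if $h_A\le h_0$, these fractions have at least $X^{2h_A(1-\eps)}$ distinct denominators up to $X$ for all sufficiently large $X$.
\end{cor}

All three results come from Theorem~\ref{thm:core}, on traces of products of positive matrices. Suppose that too many pairs of words have nearly equal traces. Then many of these pairs share some prescribed subwords. We show that the shared subwords are almost determined by the rest of the pair. Removing them leaves shorter words with a higher density of coincidences, and after boundedly many steps the density exceeds its maximum possible value.

The shared subwords are recovered by a slicing estimate for products of Cantor sets, Proposition~\ref{prop:slice}. Its proof follows Furstenberg's idea of magnifying a slice until its slope becomes generic \cite{Fur}, which was developed further in \cite{HSh,Shm,Wu}. Comparing words with common subwords is a device also used by Bourgain and Dyatlov \cite{BD}. The two substantial results that we quote are a renewal theorem \cite{Li} and, for Theorem~\ref{thm1}, the dimension formula of Hochman and Solomyak \cite{HS}.

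We do not remove $\eps$ for any fixed group, and our thresholds are effective but very poor. Section~\ref{sec:prelim} contains the preliminaries, Section~\ref{sec:sparse} the theorem on positive matrices, and Section~\ref{sec:results} the proofs of the results above. Examples and open problems are in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

We replace each Fuchsian group by its preimage in $\SL(2,\R)$, and put $\ell(\gamma)=0$ if $\gamma$ is not hyperbolic. The symbol $\|\cdot\|$ denotes the Euclidean norm and the associated operator norm. Thus $\gamma$ moves the point $i$ of the upper half-plane by the distance $\log\|\gamma\|^2\ge\ell(\gamma)$.

By a \emph{real conjugate} of $\Gamma$ we mean an injective homomorphism $\gamma\mapsto\gamma^\sigma$ from $\Gamma$ to $\SL(2,\R)$, with algebraic matrix entries, such that $\tr\gamma^\sigma=\sigma(\tr\gamma)$ for an embedding $\sigma$ of the trace field. If $\Gamma$ is semi-arithmetic, then each real place at which its quaternion algebra splits gives a real conjugate of $\Gamma^{(2)}$; see \cite[Section~2]{BCDT1}.

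\begin{definition}\label{def:mean}
Let $\Gamma$ be semi-arithmetic. For hyperbolic $\gamma\in\Gamma^{(2)}$ put $s(\gamma)=\max_\sigma\ell(\gamma^\sigma)/\ell(\gamma)$, where $\sigma$ runs over the split places. The \emph{mean stretch} $\bar\delta(\Gamma)$ is the supremum of the numbers $s$ for which
\[\limsup_{T\to\infty}\frac1T\log\#\{[\gamma]\mid \ell(\gamma)\le T,\ s(\gamma)\ge s\}=1,\]
where $[\gamma]$ runs over the hyperbolic conjugacy classes of $\Gamma^{(2)}$.
\end{definition}

An equivariant Lipschitz map bounds every ratio $s(\gamma)$, so $1\le\bar\delta(\Gamma)\le\delta(\Gamma)$.

We next consider \emph{positive} matrices, that is, matrices with positive entries. Put $v(x)=(x,1-x)^{\mathsf T}$ for $x\in[0,1]$, and write $|\cdot|$ for the sum of the coordinates of a non-negative vector. A positive $a\in\SL(2,\R)$ acts on $[0,1]$ by the rule $av(x)=|av(x)|\,v(a\cdot x)$. Taking determinants gives
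\begin{equation}\label{eq:diff}
a\cdot x-a\cdot x'=\frac{x-x'}{|av(x)|\,|av(x')|}.
\end{equation}

\begin{definition}\label{def:sparse}
Let $0<\kappa<1$. A set $\cA\subset\SL(2,\R)$ of $q\ge2$ positive matrices is a \emph{$\kappa$-sparse system} if there is $\chi>0$ such that:
\begin{enumerate}
\item[(S1)] the intervals $a\cdot[0,1]$, $a\in\cA$, are pairwise disjoint, and so are the intervals $a^{\mathsf T}\cdot[0,1]$;
\item[(S2)] $e^{\chi}\le\|a\mathbf u\|^2\le e^{(1+\kappa)\chi}$ for all $a\in\cA\cup\cA^{\mathsf T}$ and all non-negative unit vectors $\mathbf u$;
\item[(S3)] $q\le e^{\kappa\chi}$.
\end{enumerate}
\end{definition}

Condition (S1) implies that $\cA$ freely generates a semigroup, and we identify words with their products. It also implies that two different letters have four distinct fixed points on the projective line, so $\cA$ generates a Zariski dense group. Let $g>0$ be the least distance between two intervals of the same family in (S1). Let $Z\subset(0,1)$ be the union of the intervals of both families.

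Let $w$ be a word of length $t$ in $\cA$ or in $\cA^{\mathsf T}$. By \eqref{eq:diff} and (S2),
\begin{equation}\label{eq:contr}
|w\cdot x-w\cdot x'|\le2e^{-\chi t}|x-x'|.
\end{equation}
If $r_i$ and $c_j$ are the row and column sums of $w$, and $S$ is the sum of all entries, then $Sw_{ij}=r_ic_j\pm1$ and $r_ic_j\ge e^{\chi t}$. Therefore, entry by entry,
\begin{equation}\label{eq:rank}
w=S\,v(w\cdot\half)\,v(w^{\mathsf T}\cdot\half)^{\mathsf T}\,\bigl(1+O(e^{-\chi t})\bigr).
\end{equation}

Fix a non-zero $2\times2$ matrix $M$ with non-negative entries, and put
\[\Phi(w)=\log\tr(wM).\]
The next lemma shows that the difference of two values of $\Phi$ depends only on the places where the words differ and on the letters near them.

\begin{lemma}\label{lem:local}
Let $w,w'\in\cA^n$ agree outside intervals $J_1,\dots,J_k\subset[1,n]$, and let $A_i,A_i'$ be their subwords on $J_i$. Let $t$ be large. Suppose that the $J_i$, together with the $2k$ intervals of length $t$ immediately before and after them, are pairwise disjoint and lie in $[1,n]$. Let $P_i$ and $Q_i$ be the subwords of length $t$ before and after $J_i$. Then
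\begin{gather*}
\Phi(w)-\Phi(w')=\sum_{i=1}^k\psi_i(P_i^{\mathsf T}\cdot\half,\;Q_i\cdot\half)+O(ke^{-\chi t}),\\
\psi_i(\zeta,\xi)=\log\frac{\langle v(\zeta),A_iv(\xi)\rangle}{\langle v(\zeta),A'_iv(\xi)\rangle}.
\end{gather*}
Suppose also that $A_i$ and $A_i'$ have different first letters and different last letters. Then on $[0,1]^2$ the first partial derivatives of $\psi_i$ have absolute value between $g$ and $C$, and the second ones have absolute value at most $C$. Here $C$ depends only on $\cA$.
\end{lemma}

\begin{proof}
Read $wM$ cyclically. The factor between $A_i$ and $A_{i+1}$ is $Q_iE_iP_{i+1}$, where $E_i$ is a non-zero non-negative matrix. Apply \eqref{eq:rank} to $Q_i$ and $P_{i+1}$. Up to entrywise factors $1+O(e^{-\chi t})$, this product is a positive multiple of $v(Q_i\cdot\half)\,v(P_{i+1}^{\mathsf T}\cdot\half)^{\mathsf T}$, and the multiple is the same for $w$ and $w'$. All terms in the expansion of the trace are non-negative, so the formula follows.

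Put $z=A_i^{\mathsf T}\cdot\zeta$ and $z'=(A_i')^{\mathsf T}\cdot\zeta$. Direct differentiation gives
\[\frac{\partial\psi_i}{\partial\xi}=\frac{z-z'}{\langle v(z),v(\xi)\rangle\,\langle v(z'),v(\xi)\rangle}.\]
Since the last letters differ, $|z-z'|\ge g$. Since $z,z'\in Z$, each factor of the denominator lies between a positive constant and $1$. By \eqref{eq:contr}, the derivatives of $z$ and $z'$ in $\zeta$ are bounded. This gives the bounds for $\partial\psi_i/\partial\xi$ and its derivatives. Transposing gives those for $\partial\psi_i/\partial\zeta$.
\end{proof}

We end this section with two results on random products. In both, $\cZ\subset\SL(2,\R)$ is a finite set generating a Zariski dense group, and $X_1,X_2,\dots$ are independent and uniformly distributed in $\cZ$. We write $\chi_0>0$ for the almost sure limit of $\frac1n\log\|X_1\cdots X_n\|^2$.

\begin{theorem}[{\cite[Theorem 1.1]{Li}}]\label{thm:renewal}
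For every $f\in C_c^2(\R)$,
\[\lim_{t\to\infty}\sum_{n\ge0}\mathbb E\,f\bigl(\log\|X_n\cdots X_1\mathbf u\|^2-t\bigr)=\frac1{\chi_0}\int f,\]
uniformly in the unit vector $\mathbf u$.
\end{theorem}

Results of this type go back to Kesten and to Guivarc'h and Le Page. We need only one consequence. For every $\rho>0$ there is $t_0$ such that, for all $\mathbf u$ and all $t\ge t_0$,
\begin{equation}\label{eq:renewal}
\mathbb P\bigl(\log\|X_n\cdots X_1\mathbf u\|^2\in[t,t+\rho]\text{ for some }n\bigr)\le3\rho/\chi_0.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.1]{HS}}]\label{thm:HS}
Suppose that the elements of $\cZ$ have algebraic entries and freely generate a semigroup. Then the stationary measure $\nu$ on the projective line satisfies
\[\lim_{r\to0}\frac{\log\nu(B(\xi,r))}{\log r}=\min\Bigl\{1,\frac{\log|\cZ|}{\chi_0}\Bigr\}\quad\text{for $\nu$-almost every }\xi.\]
\end{theorem}

\section{Traces of a sparse system}\label{sec:sparse}

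We first show that a smooth equation in boundedly many words has very few solutions, once a small set of exceptional tuples is discarded. It is essential that this set does not depend on the equation.

\begin{proposition}\label{prop:slice}
Let $\cA$ be a $\kappa$-sparse system, let $C\ge1$, and let $d$ be a positive integer with $3d\kappa<1$. Let each of $\cA_1,\dots,\cA_d$ be $\cA$ or $\cA^{\mathsf T}$. For all large $L$ there is a set $\cG_L\subset\cA_1^L\times\dots\times\cA_d^L$, whose complement has proportion exponentially small in $L$, with the following property. If $\Psi$ is a $C^2$ function on $[0,1]^d$ with $C^{-1}\le|\partial_i\Psi|\le C$ and $|\partial_i\partial_j\Psi|\le C$ for all $i,j$, then at most $q^{2d\kappa L}$ tuples $(u_1,\dots,u_d)\in\cG_L$ satisfy
\begin{equation}\label{eq:slice}
|\Psi(u_1\cdot\half,\dots,u_d\cdot\half)|\le Ce^{-\chi L}.
\end{equation}
\end{proposition}

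\begin{proof}
The constants implied in this proof depend only on $\cA$, $d$ and $C$.

\emph{Step 1: magnification.} For a word $P$ put $H(P)=\log(\|P^{\mathsf T}\mathbf e\|^2/2)$, where $\mathbf e=(1,1)^{\mathsf T}$. By (S2), appending a letter increases $H$ by an amount in $[\chi,(1+\kappa)\chi]$. With $z=P^{\mathsf T}\cdot\half$, formula \eqref{eq:diff} becomes
\begin{equation}\label{eq:zoom}
\begin{gathered}
P\cdot x-P\cdot x'=e^{-H(P)}D(z,x,x'),\\
D(z,x,x')=\frac{\|v(z)\|^2\,(x-x')}{2\langle v(z),v(x)\rangle\langle v(z),v(x')\rangle}.
\end{gathered}
\end{equation}
The function $D$ is Lipschitz on $Z\times[0,1]^2$, and $|D|\ge|x-x'|/4$.

Given a tuple $(u_i)$ and an integer \emph{level} $j\in[0,L]$, let $P_i(j)$ be the shortest prefix of $u_i$ with $H\ge j\chi$. Put
\[t_i(j)=H(P_i(j))-j\chi\in[0,2\chi].\]
The length of $P_i(j)$ lies between $j/(1+\kappa)$ and $j$. The prefix $P_i(j+1)$ is at most one letter longer than $P_i(j)$, and whether it is longer is decided by $P_i(j)$.

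\emph{Step 2: critical levels.} Let $N$ be a large integer and put $\rho=e^{-\chi N}$. Let $\cD_N$ be the set of values $D(z,x,x')$ in which each argument has the form $w\cdot\half$, with $w$ a word of length $N$ in $\cA$ or in $\cA^{\mathsf T}$. Then $|\cD_N|\le8q^{3N}$.

Consider the finitely many vectors $c\in(\rho\Z)^d$ with $(2C)^{-1}\le|c_i|\le2C$. We call the level $j$ \emph{$c$-critical} for a tuple if there are $D_1,\dots,D_d\in\cD_N$ such that
\begin{equation}\label{eq:crit}
\max_i|D_i|\ge g/4\qquad\text{and}\qquad\Bigl|\sum_{i=1}^dc_ie^{-t_i(j)}D_i\Bigr|\le C_1\rho.
\end{equation}
The constant $C_1$ is independent of $N$ and is chosen to make the following claim true.

\emph{Let $(u_i)$ and $(u_i')$ be solutions of \eqref{eq:slice} with the same prefixes at level $j$ but not at level $j+1$, where $2N\le j<L-N$. Put $y=(u_i\cdot\half)_i$, and let $c$ be a point of $(\rho\Z)^d$ nearest to $\nabla\Psi(y)$. Then $j$ is $c$-critical for $(u_i)$.}

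To see this, write $y_i=P_i(j)\cdot x_i$ and $y_i'=u_i'\cdot\half=P_i(j)\cdot x_i'$, where $x_i$ and $x'_i$ are the images of $\half$ under the remaining letters. Put $z_i=P_i(j)^{\mathsf T}\cdot\half$. By \eqref{eq:zoom}, $|y_i-y_i'|=O(e^{-\chi j})$. Taylor's formula gives
\[\sum_i\partial_i\Psi(y)(y_i-y_i')=O(e^{-\chi L}+e^{-2\chi j}).\]
Multiplying by $e^{\chi j}$, we obtain
\[\sum_i\partial_i\Psi(y)\,e^{-t_i(j)}D(z_i,x_i,x_i')=O(\rho).\]
Each of $z_i,x_i,x_i'$ is defined by a word of at least $N$ letters. By \eqref{eq:contr}, keeping only the first $N$ letters changes it by $O(\rho)$. For at least one $i$ the words defining $x_i$ and $x_i'$ begin with different letters, and then the resulting $D_i$ satisfies $|D_i|\ge g/4$. The claim follows.

\emph{Step 3: critical levels are rare.} Choose the letters of the tuple independently and uniformly. Fix $c$, and condition on the prefixes at level $j-j_0$, where $j_0$ is large in terms of $N$. The letters following these prefixes are still independent and uniform.

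Fix $D_1,\dots,D_d$ and an index $i$ with $|D_i|\ge g/4$, and condition also on the words $u_{i'}$ with $i'\ne i$. Inequality \eqref{eq:crit} now confines $t_i(j)$ to an interval of length $O(\rho)$. By \eqref{eq:renewal}, applied to $\cZ=\cA_i^{\mathsf T}$, this event has probability $O(\rho)$. Summing over the choices and using (S3), we find that $j$ is $c$-critical with conditional probability
\[O(q^{3dN}\rho)=O(e^{-(1-3d\kappa)\chi N}).\]
Fix $N$ so that this is at most $\kappa/4$, and then fix $j_0$.

Whether $j$ is $c$-critical depends only on the prefixes at level $j$. So within each residue class modulo $j_0$, the number of $c$-critical levels $j\ge j_0$ is stochastically dominated by a binomial variable with success probability $\kappa/4$. Let $\cG_L$ consist of the tuples that have at most $\kappa L/2$ $c$-critical levels for every $c$. By Chernoff's inequality its complement is exponentially small.

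\emph{Step 4: counting.} Form the rooted tree whose vertices at level $j$ are the tuples $(P_i(j))_i$ arising from solutions of \eqref{eq:slice} in $\cG_L$. Each vertex has at most $q^d$ children. By the claim, the path of a solution contains at most $2N+\kappa L/2$ branching vertices before level $L-N$. Hence there are at most $q^{d(2N+\kappa L/2)}$ vertices at level $L-N$. Each of them determines all but at most $\kappa L+N$ letters of each word. The number of solutions is therefore at most $q^{d(3N+3\kappa L/2)}$, which is at most $q^{2d\kappa L}$ for large $L$.
\end{proof}

\begin{theorem}\label{thm:core}
For every $\eps>0$ there is $\kappa>0$ with the following property. For every $\kappa$-sparse system $\cA$ and every non-zero non-negative matrix $M$, the function $w\mapsto\tr(wM)$ takes at least $q^{(1-\eps)n}$ values on $\cA^n$ for all sufficiently large $n$.
\end{theorem}

\begin{proof}
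It is enough to obtain $q^{(1-2\eps)n}$ values for $0<\eps<1$.

\emph{Step 1: parameters.} Put $\eta=\eps^2/20$ and $j_*=\lceil3/\eps^2\rceil$. Starting from $\alpha_0=\beta_0=K_0=1$, define
\[\lambda_j=\min\Bigl\{\beta_j,\frac{\eps\eta\alpha_j}{3K_j}\Bigr\},\quad\alpha_{j+1}=\eta\alpha_j,\quad\beta_{j+1}=\frac{\eta\lambda_j}3,\quad K_{j+1}=\frac1{\lambda_j}.\]
Choose $\kappa<\eta/2$ with $\kappa<\lambda_j/6$ for all $j<j_*$. This choice depends only on $\eps$. From now on $\cA$ and $M$ are fixed, $n$ is large, and $L_j=\lfloor\lambda_jn\rfloor$.

We call a word in $\cA^n$ \emph{good} if the following holds for all $j<j_*$ and all $k\le1/\lambda_j$. Whenever $P_1,Q_1,\dots,P_k,Q_k$ are subwords of length $L_j$ in disjoint positions, the tuple $(P_1^{\mathsf T},Q_1,\dots,P_k^{\mathsf T},Q_k)$ belongs to the set $\cG_{L_j}$ of Proposition~\ref{prop:slice}. That proposition applies with $d=2k$, because $6k\kappa<1$. We take its constant $C$ large in terms of $\cA$ and $\eps$. There are polynomially many conditions, each failing with exponentially small probability, so at least half of the words are good.

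Let $I\subset[1,n]$ be non-empty. A \emph{filling} of $I$ is the restriction of a good word to $I$. A \emph{background} is an arbitrary assignment $b$ of letters to the complement of $I$. Let $N(I,m)$ be the maximum, over all backgrounds $b$, of the number of pairs of fillings $(u,u')$ with
\[|\Phi(u,b)-\Phi(u',b)|\le e^{-\chi m}.\]
Clearly $N(I,m)\le q^{2|I|}$. Put $\theta_j=\eps+j\eps^2/3$, and consider the following statement.

\begin{enumerate}
\item[$(*_j)$] There are a union $I$ of at most $K_j$ intervals, with $|I|\ge\alpha_jn$, and a number $m\ge\beta_jn$ such that $N(I,m)\ge q^{(1+\theta_j)|I|}$.
\end{enumerate}

If $\tr(wM)$ takes fewer than $q^{(1-2\eps)n}$ values, the Cauchy--Schwarz inequality gives $(*_0)$ with $I=[1,n]$. On the other hand, $(*_j)$ forces $\theta_j\le1$, so $(*_{j_*})$ is false. It remains to show that $(*_j)$ implies $(*_{j+1})$ for $j<j_*$. We assume $(*_j)$, fix a background attaining the maximum, and drop the index $j$. Note that $L\le m$.

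\emph{Step 2: pairs with common subwords.} Put $\tau=\theta-3\eta$, so that $0.85\,\eps\le\tau<1$. Put $c=\lceil2L/\tau\rceil$, so that $2L<c\le3L/\eps$. Cut each interval of $I$ into \emph{cells} of length $c$ and a remainder shorter than $c$. There are at most $1/\lambda$ cells, and the remainders have total length at most $Kc\le\eta|I|$.

Let $U\subset I$ consist of the remainders together with the first $L$ and the last $L$ positions of every cell. Then
\[|U|\le\tau|I|+\eta|I|=(\theta-2\eta)|I|.\]

Divide $\R$ into intervals of length $e^{-\chi m}$, and let $n_p$ be the number of fillings for which $\Phi$ lies in the $p$-th interval. Then $N(I,m)\le3\sum n_p^2$. By Cauchy--Schwarz, the number of pairs of fillings that lie in the same interval and agree on $U$ is at least
\[q^{-|U|}\sum n_p^2\ge\tfrac13q^{(1+2\eta)|I|}.\]
At most $q^{|I|}$ of these pairs have $u=u'$.

For each remaining pair, and each cell in which $u$ and $u'$ differ, record the interval from the first difference to the last difference in that cell. There are only polynomially many possible records. Hence some record $J_1,\dots,J_k$, with $1\le k\le1/\lambda$, belongs to a set $\mathcal P$ of pairs with
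\begin{equation}\label{eq:lower}
|\mathcal P|\ge q^{(1+\eta)|I|}.
\end{equation}
Put $J=J_1\cup\dots\cup J_k$. The $L$ positions before $J_i$ and the $L$ positions after it lie in the same cell as $J_i$. We call these $2k$ intervals the \emph{flanks}. They are disjoint from each other and from $J$.

\emph{Step 3: counting $\mathcal P$ from above.} Put $m'=\lfloor\eta L/2\rfloor$. We specify a pair $(u,u')\in\mathcal P$ in four stages.
\begin{enumerate}
\item[(a)] Choose the common letters in $I$ outside $J$ and the flanks. There are $q^{|I|-|J|-2kL}$ choices.

\item[(b)] In each flank choose the $2m'$ letters nearest to its interval $J_i$. There are at most $q^{2k\eta L}$ choices.

\item[(c)] Choose the restrictions $u_J,u'_J$, which are fillings of $J$. Let $b'$ be any background for $J$ that extends the letters chosen in (b). Apply Lemma~\ref{lem:local} with $t=2m'$ to the original two words, and again to $(u_J,b')$ and $(u_J',b')$. The main terms coincide, so
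\[|\Phi(u_J,b')-\Phi(u_J',b')|\le e^{-\chi m}+O(ke^{-2\chi m'})\le e^{-\chi m'}.\]
There are therefore at most $N(J,m')$ choices.

\item[(d)] Choose the words $P_i,Q_i$ on the flanks. The function $\Psi=\sum_i\psi_i$ of $2k$ variables is determined by $u_J$ and $u_J'$. By the definition of $J_i$, the two subwords on it have different first letters and different last letters. Lemma~\ref{lem:local} with $t=L$ shows that $\Psi$ satisfies the hypotheses of Proposition~\ref{prop:slice}, and that $(P_1^{\mathsf T},Q_1,\dots,P_k^{\mathsf T},Q_k)$ solves \eqref{eq:slice}. This tuple lies in $\cG_L$, because $u$ is the restriction of a good word. So there are at most $q^{4k\kappa L}\le q^{2k\eta L}$ choices.
\end{enumerate}
Comparing the product of these bounds with \eqref{eq:lower} gives
\begin{equation}\label{eq:incr}
\log_qN(J,m')\ge|J|+(1-2\eta)\,2kL+\eta|I|.
\end{equation}

\emph{Step 4: the increment.} Since $N(J,m')\le q^{2|J|}$, inequality \eqref{eq:incr} gives $|J|\ge\eta|I|\ge\alpha_{j+1}n$. We also have $k\le K_{j+1}$ and $m'\ge\beta_{j+1}n$.

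Each $J_i$ has length at most $c-2L\le2L(1-\tau)/\tau+1$. Hence
\[2kL\ge\frac{\tau}{1-\tau}(|J|-k)\ge\tau(1+\tau)|J|-2k.\]
For large $n$ the term $2k$ is smaller than $\eta|I|$. Finally,
\[(1-2\eta)\tau(1+\tau)\ge\tau+\tau^2-4\eta\ge\theta-7\eta+0.72\,\eps^2\ge\theta+\eps^2/3.\]
Thus \eqref{eq:incr} gives $N(J,m')\ge q^{(1+\theta_{j+1})|J|}$, which proves $(*_{j+1})$.
\end{proof}

\section{Main results}\label{sec:results}

To apply Theorem~\ref{thm:core} we must find sparse systems with nearly full growth rate. The first lemma selects them among positive matrices. The second is a version of the argument of Abels, Margulis and Soifer \cite{AMS}, and it produces positive matrices.

\begin{lemma}\label{lem:select}
Let $\cW\subset\SL(2,\R)$ be a finite set of matrices with all entries in $[C^{-1}e^{R/2},Ce^{R/2}]$. Suppose that each interval $w\cdot[0,1]$, $w\in\cW$, meets $w'\cdot[0,1]$ for at most $m$ elements $w'\in\cW$, and that the same holds for the transposes.
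\begin{enumerate}
\item[(i)] There is a subset of $\cW$ with at least $|\cW|/(2m)$ elements that satisfies \textup{(S1)}. If $R$ is large in terms of $C$ and $\kappa$, it also satisfies \textup{(S2)} with $\chi=R-2\log C$.
\item[(ii)] If $\cW$ lies in a discrete group $\Gamma$, then $m$ can be chosen to depend only on $\Gamma$ and $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the elements greedily. Each choice excludes at most $2m$ elements, itself included, which gives (S1). For a non-negative unit vector $\mathbf u$ we have $C^{-1}e^{R/2}\le\|w\mathbf u\|\le2Ce^{R/2}$, and likewise for $w^{\mathsf T}$. This gives (S2).

By \eqref{eq:diff} the intervals have length $O(e^{-R})$. If $w\cdot[0,1]$ meets $w'\cdot[0,1]$, then the determinant of a column of $w$ and a column of $w'$ is $O(1)$. Up to sign these determinants are the entries of $w^{-1}w'$. In the same way, $w'w^{-1}$ is bounded if the transposed intervals meet. Discreteness now gives (ii).
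\end{proof}

\begin{lemma}\label{lem:positive}
Let $\Gamma$ be a non-elementary Fuchsian group, and let $\gamma\mapsto\gamma^\sigma$ be an injective homomorphism to $\SL(2,\R)$. There are a constant $C$ and finitely many triples $(f,b,b')\in\Gamma\times\mathrm{GL}(2,\R)^2$ with the following property. If $\|\gamma\|\ge C$ and $\|\gamma^\sigma\|\ge C$, then for one of the triples and suitable signs,
\[\pm\,b\,f\gamma\,b^{-1}/\|\gamma\|\qquad\text{and}\qquad\pm\,b'\,(f\gamma)^\sigma\,(b')^{-1}/\|\gamma^\sigma\|\]
have all their entries in $[C^{-1},C]$.
\end{lemma}

\begin{proof}
The matrix $\gamma/\|\gamma\|$ is within $\|\gamma\|^{-2}$ of the compact set of rank one matrices of norm one, and the same holds for $\gamma^\sigma$. Let $E,E'$ be two matrices in this set.

Both $\Gamma$ and its image contain non-abelian free groups, so both are Zariski dense. The identity component of the Zariski closure of $\{(f,f^\sigma)\mid f\in\Gamma\}$ is irreducible and projects onto each factor. Neither $\tr(fE)$ nor $\tr(f^\sigma E')$ vanishes identically on it, so some $f\in\Gamma$ makes both non-zero.

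A real rank one matrix with non-zero trace is conjugate, up to sign, to a positive matrix. The required bounds then hold in a neighbourhood of $(E,E')$, and compactness finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\kappa$ be given by Theorem~\ref{thm:core} for $\eps/2$, and put $h_0=\kappa/3$. Let $0<h'<h$. By the definition of the critical exponent, there are arbitrarily large $R$ for which the number of $\gamma\in\Gamma$ with $e^R\le\|\gamma\|^2<e^{R+1}$ lies between $e^{h'R}$ and $e^{2hR}$.

Apply Lemma~\ref{lem:positive} with the identity homomorphism, keep the most frequent triple, and then apply Lemma~\ref{lem:select}. We obtain a $\kappa$-sparse system in a conjugate of $\Gamma$, with $\log q\ge h'R-O(1)$ and $\|a\|^2\le e^{R+O(1)}$ for every letter $a$. The constants do not depend on $R$.

Words of length $n$ in this system are hyperbolic, with translation length at most $n(R+O(1))$. By Theorem~\ref{thm:core} with $M=I$, they have at least $q^{(1-\eps/2)n}$ distinct positive traces. Therefore
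\[\liminf_{T\to\infty}\frac{\log\cL_\Gamma(T)}T\ge\Bigl(1-\frac\eps2\Bigr)\frac{h'R-O(1)}{R+O(1)}.\]
Letting $R\to\infty$ and then $h'\to h$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Consider the products of a positive even number of matrices $\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ with $a\in A$. They are positive elements of $\SL(2,\Z)$, and the ratios of their entries are bounded in terms of $A$. The lower right entry is the denominator of the corresponding continued fraction. By \cite{Hen}, the number of these products with $\|w\|^2\le e^R$ is $e^{h_AR+o(R)}$.

Lemma~\ref{lem:select} therefore gives sparse systems among them exactly as in the previous proof, with no need for Lemma~\ref{lem:positive}. Apply Theorem~\ref{thm:core} with $M=\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$. Words of length $n$ have denominators at most $e^{n(R+1)/2}$, and the result follows.
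\end{proof}

A Galois conjugate of a Fuchsian group is usually not discrete, so Lemma~\ref{lem:select}(ii) is not available for it. Theorem~\ref{thm:HS} takes its place. Passing from a dimension formula to a separated subsystem is a standard step; compare \cite{PS}.

\begin{theorem}\label{thm:conj}
For every $\eps>0$ there is $h_1>0$ with the following property. Let $\Gamma$ be a non-elementary Fuchsian group with a real conjugate $\sigma$, and let $0<h\le h_1s$. Suppose that, for arbitrarily large $R$, at least $e^{hR}$ elements of $\Gamma$ satisfy
\[\|\gamma\|^2\le e^R\qquad\text{and}\qquad\|\gamma^\sigma\|^2\ge e^{sR}.\]
Then $\liminf_{T\to\infty}T^{-1}\log\cL_\Gamma(T)\ge(1-\eps)h$.
\end{theorem}

\begin{proof}
Let $\kappa$ be given by Theorem~\ref{thm:core}, and put $h_1=\kappa/4$.

\emph{Step 1: a free semigroup.} Take a large $R$ as in the hypothesis. A proportion $\gg1/R$ of the given elements have $\log\|\gamma\|^2$ in a common unit interval. By discreteness this interval tends to infinity with $R$. Lemmas~\ref{lem:positive} and~\ref{lem:select} now give a set $\cY\subset\Gamma$ with the following properties:
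\begin{enumerate}
\item[(a)] $H=\log|\cY|$ satisfies $hR-O(\log R)\le H\le hR$;
\item[(b)] after a conjugation and changes of sign, $\cY$ consists of positive matrices, satisfies (S1), and has $\|y\|^2\le e^{R+O(1)}$ for all $y\in\cY$;
\item[(c)] after a conjugation and changes of sign, $\cY^\sigma$ becomes a set $\cZ$ of matrices with all entries at least $e^{sR/2-O(1)}$.
\end{enumerate}
By (b), different words in $\cY$ are different even up to sign, and $\cY$ generates a non-elementary group. Since $\gamma\mapsto\gamma^\sigma$ is injective, $\cZ$ freely generates a semigroup and generates a Zariski dense group. By (c), its exponent satisfies $\chi_0\ge sR-O(1)$. Hence $H\le\kappa\chi_0/2$ for large $R$.

The conclusion of Theorem~\ref{thm:HS} is unaffected by conjugation and by signs. So the stationary measures $\nu$ of $\cZ$ and $\nu'$ of $\cZ^{\mathsf T}$, which are supported in $[0,1]$, both have local dimension $H/\chi_0$ almost everywhere.

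\emph{Step 2: a sparse system.} Let $\eta>0$ be small and $N$ large. The limit point of a random infinite word has law $\nu$, and it lies in $w\cdot[0,1]$, where $w$ is the prefix of length $N$. Therefore at least half of the words $w\in\cZ^N$ satisfy all of the following:
\begin{itemize}
\item $\bigl|\log\|w\|^2-\chi_0N\bigr|\le\eta N$;
\item the $e^{-(\chi_0-2\eta)N}$-neighbourhood of $w\cdot[0,1]$ has $\nu$-measure at most $e^{-(H-3\eta)N}$;
\item the same bound holds for $w^{\mathsf T}\cdot[0,1]$ and $\nu'$.
\end{itemize}
Let $\cW$ be the set of these words. The entries of a word in $\cZ$ are comparable with its norm, with constants depending only on $\cZ$. So the intervals $w\cdot[0,1]$, $w\in\cW$, have length $O(e^{-(\chi_0-\eta)N})$. If one of them meets another, it lies in the above neighbourhood of the other.

Since $\nu=e^{-HN}\sum_{w\in\cZ^N}w_*\nu$, each of these intervals meets at most $e^{3\eta N}$ of them. The same holds for the transposes. Keep the words whose value of $\log\|w\|^2$ lies in the most frequent unit interval, and apply Lemma~\ref{lem:select}(i). We obtain $\cA\subset\cZ^N$ satisfying (S1) and (S2), with
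\[\chi\ge(\chi_0-2\eta)N,\qquad(H-4\eta)N\le\log q\le HN.\]
For small $\eta$ this implies (S3), so $\cA$ is $\kappa$-sparse.

\emph{Step 3: counting lengths.} A word of length $n$ in $\cA$ corresponds to a product $\gamma$ of $Nn$ elements of $\cY$. By (b), $\gamma$ is hyperbolic and $\ell(\gamma)\le Nn(R+O(1))$. By Theorem~\ref{thm:core}, $|\tr\gamma^\sigma|$ takes at least $q^{(1-\eps)n}$ values on these products. Elements of equal length have equal traces up to sign, and hence equal values of $|\tr\gamma^\sigma|$. Thus
\[\liminf_{T\to\infty}\frac{\log\cL_\Gamma(T)}T\ge(1-\eps)\frac{H-4\eta}{R+O(1)}.\]
Let $\eta\to0$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $h_1$ from Theorem~\ref{thm:conj} for $\eps/2$, and put $s_0=3/h_1$. Suppose that $\bar\delta(\Gamma)>s_0$, and let $1/2<h<h'<1$.

There are finitely many split places, and only $O(e^{T/2})$ conjugacy classes have length below $T/2$. So for one place $\sigma$ and arbitrarily large $T$, at least $e^{h'T}$ classes of $\Gamma^{(2)}$ satisfy
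\[T/2\le\ell(\gamma)\le T\qquad\text{and}\qquad\ell(\gamma^\sigma)\ge s_0\ell(\gamma).\]
Every closed geodesic meets a fixed compact subset of the surface, so each class has a representative with $\|\gamma\|^2\le e^{T+O(1)}$. This representative also satisfies $\|\gamma^\sigma\|^2\ge e^{s_0T/2}$.

Theorem~\ref{thm:conj} therefore applies to $\Gamma^{(2)}$ with $s=s_0/3$. It gives $\liminf T^{-1}\log\cL_\Gamma(T)\ge(1-\eps/2)h$, and we let $h\to1$.
\end{proof}

\section{Semi-arithmetic groups with large mean stretch}\label{sec:examples}

The hypothesis of Theorem~\ref{thm1} holds for the groups $\Gamma_n$ of \cite[Section~5]{BCDT1}. Put $u=(2+\sqrt3)^n$. Consider the trirectangle with acute angle $\pi/3$ whose two sides opposite to this angle have lengths $x$ and $y$, where
\[\sinh x=u/2,\qquad\sinh y=1/u.\]
The group $\Gamma_n$ is the orientation-preserving subgroup of its reflection group. It is semi-arithmetic, with invariant trace field $\mathbb Q(\sqrt3)$ and arithmetic dimension two.

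\begin{proposition}
The mean stretch of $\Gamma_n$ tends to infinity. Consequently, for every $\eps>0$ and all large $n$, the group $\Gamma_n$ has at least $e^{(1-\eps)T}$ distinct lengths up to $T$ for all large $T$.
\end{proposition}

\begin{proof}
The traces of $\Gamma_n^{(2)}$ are Laurent polynomials in $u$ with rational coefficients, and the non-trivial conjugation replaces $u$ by $1/u$. So the conjugate representation is the Fuchsian representation of the trirectangle with parameter $1/u$.

Fix a closed surface $S$ that covers the orbifold regularly and whose group lies in $\Gamma_n^{(2)}$. The two representations give hyperbolic structures on $S$, with Liouville currents $\Lambda_n$ and $\Lambda_n'$. In the first structure the curves over the side $y$ are pinched as $n\to\infty$. In the second, the curves over the side $x$ are pinched.

By Bonahon's theorem \cite{Bon}, along a subsequence there are $t_n,t_n'\to0$ such that $t_n\Lambda_n$ and $t_n'\Lambda_n'$ converge to non-zero measured laminations. These descend to the orbifold, which is a sphere with four cone points, and they do not cross the respective pinched curves. They are therefore multiples of these curves, and they have positive intersection number. Hence $i(\Lambda_n,\Lambda_n')\to\infty$, whereas $i(\Lambda_n,\Lambda_n)$ is constant.

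By the equidistribution of closed geodesics \cite{Bow}, the average of $\ell(\gamma^\sigma)/\ell(\gamma)$ over the geodesics of $S$ of length at most $T$ converges to $i(\Lambda_n,\Lambda_n')/i(\Lambda_n,\Lambda_n)$. For fixed $n$ the ratios are bounded, so a positive proportion of them exceed half of this limit. Thus $\bar\delta(\Gamma_n)\to\infty$.
\end{proof}

Some hypothesis on the size of $\bar\delta$ or $h$ is necessary in our theorems. Arithmetic groups have $\bar\delta=1$ and only $O(e^{T/2})$ lengths, and the same bound holds for every subgroup of $\SL(2,\Z)$. It remains open whether the loss $\eps$ is necessary for a fixed group. Our proof cannot decide this, because the precision retained after the first increment is proportional to the excess of coincidences, and the later steps need that precision to be large compared with the number of letters.

\begin{problem}
Does every semi-arithmetic group of sufficiently large mean stretch have $e^{T-o(T)}$ distinct lengths up to $T$?
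\end{problem}

\begin{problem}
Does every finite alphabet $A$ with $h_A<1/2$ give $X^{2h_A-o(1)}$ distinct denominators up to $X$?
\end{problem}

\end{document}
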